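\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\head}[1]{\vspace{2mm}\noindent{\bf #1}\quad}
\newcommand{\eop}{\hfill$\Box$\vspace{2mm}}

\begin{document}

\title{Symplectic rigidity of compact Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a K\"ahler manifold symplectomorphic to an irreducible
Hermitian symmetric space of compact type is biholomorphic to it. The
Gromov--Witten invariants with a point insertion give the characteristic
numbers of the space of lines through a general point, and we show that
these numbers determine that space. For the Grassmannians this requires an
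extension of Ein's theorem on small dual varieties to ample and spanned line
bundles, which we obtain from the Seidel representation. Examples show that
neither irreducibility nor symmetry can be dropped.
\end{abstract}

\section{Introduction and main results}

Hirzebruch and Kodaira [HiKo], completed by Yau [Yau], showed that a
K\"ahler manifold homeomorphic to $\PP^n$ is biholomorphic to $\PP^n$.
Brieskorn [Br] proved the analogue for quadrics of dimension at least three,
provided in even dimension that the canonical bundle is not ample. These
spaces are recognized by the divisibility of their first Chern classes
[KoOc]. For the other irreducible Hermitian symmetric spaces $S$ of compact
type this does not suffice, apart from a few spaces covered by the
classification of Fano manifolds of coindex at most three.

Hwang and Mok [HM1] proved that every such $S$ is rigid under K\"ahler
deformation. Their argument needs a holomorphic family whose general member
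is $S$. Since the members of such a family are symplectomorphic, one may ask
whether the symplectic structure alone determines the complex structure.
The closest result we know is due to Starr [St]: a K\"ahler manifold
symplectically deformation equivalent to a rational homogeneous space is
rationally connected. We answer the question for all $S$. Let $\omega_S$ be
an invariant K\"ahler form.

\head{Theorem 1.1.}{\it Let $S$ be an irreducible Hermitian symmetric space
of compact type. Every compact K\"ahler manifold $(X,\omega)$ which is
symplectically deformation equivalent to $(S,\omega_S)$ is biholomorphic to
$S$.}\vspace{2mm}

Only a small part of the symplectic structure is used. Let $X$ be a Fano
manifold with $H^2(X,\Z)=\Z h$ and $h$ ample. We write
$$\langle pt,\alpha_1,\dots,\alpha_m\rangle^X,\qquad
\alpha_i\in H^\ast(X),\leqno(1.1)$$
for the genus zero Gromov--Witten invariants of $h$-degree one with a point
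insertion, the marked points being free to move.

\head{Theorem 1.2.}{\it Let $S$ be as above and let $X$ be a Fano manifold.
If an isomorphism of graded rings $H^\ast(S,\Z)\cong H^\ast(X,\Z)$ preserves
the Chern classes and the numbers {\rm (1.1)}, then $X$ is biholomorphic to
$S$.}\vspace{2mm}

We start from the idea behind Lu's estimates of symplectic capacities
[Lu, Proposition 3.1], which goes back to Koll\'ar [Ko] and Ruan [Ru]. The
rational curves of least degree through a general point neither break nor
have obstructions. Hence the corresponding invariants with a point insertion
are ordinary intersection numbers on a projective manifold $\K$. Lu uses
this to pass from complex geometry to symplectic geometry. We go the other
way, and reconstruct $\K$ from the invariants. A theorem of Mok [Mok] then
reconstructs $X$ from $\K$.

The difficulty is that $\K$ is not known to be connected, nor to be embedded
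by its natural polarization. For most Grassmannians it is not even known to
be Fano. The next result deals with this. For a line bundle $L$ put
$\gamma_i(L)=c_i(J^1L)$, where $J^1L$ is the bundle of $1$-jets.

\head{Proposition 1.3.}{\it Let $L$ be an ample and spanned line bundle on a
connected projective manifold $Y$ of dimension $d\ge3$, with
$\gamma_d(L)=0$. Then $Y$ is covered by rational curves of $L$-degree one
and of some anticanonical degree $\tau\ge(d+3)/2$. The class $A=K_Y+\tau L$
is nef, and with $j=2\tau-d-2$ one has
$$L^j\gamma_{d-j}(L)>0,\qquad
L^sA^i\gamma_{d-s-i}(L)=0\quad(0\le s<j,\ i\ge0).\leqno(1.2)$$}

For very ample $L$ the number $j$ is the dual defect. In that case the
covering lines are due to Ein [Ein], and the nefness of $A$ to Beltrametti,
Sommese and Wi\'sniewski [BSW]. Discriminants of spanned bundles were
studied in [LPS]. We use the observation of Biran and Jerby [BiJe] that a
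pencil without singular members is a Hamiltonian fibration whose Seidel
element begins with the hyperplane class.

\head{Corollary 1.4.}{\it The symplectomorphism group of $(S,\omega_S)$ acts
transitively on the path components of the space of $\omega_S$-compatible
integrable complex structures.}

\head{Remark 1.5.}The purely topological problem, in which $X$ is only
assumed homeomorphic to $S$, is not settled here.\vspace{2mm}

Section 2 collects facts on lines and states the classification theorems we
use. The results above are proved in Section 3. Section 4 gives two examples
showing the role of the hypotheses.

\section{Preliminaries on lines}

Cohomology has rational coefficients unless stated otherwise. We identify a
line bundle with its first Chern class, and a class of top degree with its
integral.

\head{2.1. Lines through a general point.}Let $Y$ be a connected projective
manifold with an ample line bundle $h$. A {\it line} is a morphism
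$\PP^1\to Y$ of $h$-degree one. Fix $r\ge2$ and a general point $y\in Y$.
Let $\K=\K_Y$ be the moduli space of lines of anticanonical degree $r$ with
a marked point mapped to $y$. A line cannot break, and every line through
$y$ is free. So $\K$ is a projective manifold of pure dimension $r-2$,
possibly empty or disconnected.

Let $p:{\mathcal U}\to\K$ be the universal curve, $\sigma$ its marked
section and $f:{\mathcal U}\to Y$ the evaluation map. Put
$$\psi=\sigma^\ast\omega_p,\qquad \kappa(\alpha)=p_\ast f^\ast\alpha,\qquad
\Gamma_Y=f_\ast[{\mathcal U}]\in H_{2r-2}(Y).$$
We call $\Gamma_Y$ the {\it cone class}. Note that $\kappa$ takes integral
classes to integral classes. By Kebekus [Ke, Theorems 3.3 and 3.4], the
tangent direction at the marked point defines a finite morphism
$\K\to\PP(T_yY)$, the {\it tangent map}. It pulls $\OO(1)$ back to $\psi$.
Thus $\psi$ is ample and spanned.

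\head{Lemma 2.1.}{\it {\rm (i)} One has $\kappa(h^{i+1})=\psi^i$ and
$$\ch(T_\K)=\frac{\psi}{1-e^{-\psi}}\,\kappa(\ch\,T_Y)-1-e^{\psi}.
\leqno(2.1)$$
In particular $-K_\K=\kappa(\ch_2T_Y)+\frac{r-2}{2}\psi$.

{\rm (ii)} Suppose that $h$ is spanned and $r\ge3$, and let $Y'\in|h|$ be
general. Then the cone class of the lines of anticanonical degree $r-1$ in
$Y'$ is $\Gamma_Y\cap Y'$.}

\head{Proof.}Part (i) is known, see [ArCa]. The class $H=f^\ast h$ has
degree one on the fibres of $p$ and vanishes on $\sigma$. Hence
$H=\sigma+\psi$ and $H^2=\psi H$. Likewise $f^\ast\alpha=\kappa(\alpha)H$ if
$\deg\alpha>0$. In $K$-theory
$$T_\K=p_!\bigl(f^\ast T_Y(-\sigma)\bigr)-p_!\bigl(T_p(-\sigma)\bigr),$$
and the last term has Chern character $1+e^\psi$. The $H^\ast(\K)$-linear
map $\theta\mapsto p_\ast(\theta e^{-\sigma}{\rm td}\,T_p)$ sends $1$ to $0$
and $e^H=1+\frac{e^\psi-1}{\psi}H$ to $e^\psi$. So it sends $H$ to
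$\psi/(1-e^{-\psi})$, and (2.1) follows from Riemann--Roch.

For (ii), choose $y$ general in $Y'$; it is then general in $Y$. The divisor
$f^\ast Y'$ equals $\sigma+p^\ast\K_{Y'}$. The section $\sigma$ has positive
dimension and is contracted by $f$, so it does not contribute.\eop

\head{2.2. Hermitian symmetric spaces.}Besides projective spaces and
quadrics, the spaces $S$ are those in the table. Here $-K_S=rh$.
$$\begin{array}{l|c|c|l}
S&\dim S&r&\K_S\\ \hline
\Gr(k,k+l),\ 2\le k\le l&kl&k+l&\PP^{k-1}\times\PP^{l-1}\\
LG_n=Sp(n)/U(n),\ n\ge3&n(n+1)/2&n+1&\PP^{n-1}\\
S_n=SO(2n)/U(n),\ n\ge5&n(n-1)/2&2n-2&\Gr(2,n)\\
E_6/P_1&16&12&S_5\\
E_7/P_7&27&18&E_6/P_1
\end{array}$$
The class $\psi$ is $\OO(1,1)$ in the first row, $\OO(2)$ in the second, and
the ample generator in the others. The tangent map is the embedding by the
complete system $|\psi|$, and two general points of $\K_S$ lie on a smooth
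conic in $\K_S$.

We need a few facts on Schubert classes. In the last four rows $b_4(S)=1$,
and in the last row also $b_6(S)=1$. For $LG_n$ the class $h^2$ is divisible
by $2$. For a Grassmannian the two Schubert surfaces are planes, and
$\kappa$ maps the dual basis of $H^4(S,\Z)$ to the two hyperplane classes of
$\K_S$. For $S_n$ the two Schubert threefolds are linear. Applying $\kappa$
twice maps the dual basis of $H^6(S,\Z)$ to the two hyperplane classes of
$\K_{\Gr(2,n)}=\PP^1\times\PP^{n-3}$.

\head{2.3. Recognition theorems.}The next two statements are quoted from the
literature.

\head{Theorem 2.2.}{\it Let $Z$ be a Fano manifold of dimension $d$ with
$-K_Z=\iota L$, where $L$ is an ample line bundle.
\begin{description}
\item[(i)] {\rm [KoOc]} If $\iota=d+1$, then $(Z,L)=(\PP^d,\OO(1))$. If
$\iota=d$, then $(Z,L)$ is a quadric. Larger values do not occur.
\item[(ii)] {\rm [Wi1]} If $2\iota\ge d+2$, then $b_2(Z)=1$ or
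$Z=\PP^{\iota-1}\times\PP^{\iota-1}$.
\item[(iii)] {\rm [Muk]} If $d=10$, $\iota=8$, $L$ is spanned and
$h^0(L)\ge16$, then $Z=S_5$.
\end{description}}

\head{Theorem 2.3.}{\it Let $X$ be a Fano manifold with $b_2(X)=1$ such that
$\K_X$ is nonempty and connected. For general $x$ let
${\mathcal C}\subset\PP(T_xX)$ be the image of the tangent map, and let
$\PP(W)$ be its linear span.
\begin{description}
\item[(i)] {\rm [HM2, \S\S1.2--1.3]} If the tangent lines of ${\mathcal C}$,
viewed as bivectors, span $\Lambda^2W$, then $W=T_xX$. The hypothesis holds
if ${\mathcal C}$ is smooth and $2(\dim{\mathcal C}+1)>\dim W$.
\item[(ii)] {\rm [Mok]} If ${\mathcal C}\subset\PP(T_xX)$ is projectively
equivalent to $\K_S\subset\PP(T_oS)$ for some $S$ in the table, then
$X\cong S$.
\item[(iii)] {\rm [HM3], [FuHw1], [FuHw2]} Suppose that ${\mathcal C}$ is a
smooth, nondegenerate, proper subvariety, and that a nonzero vector field on
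$X$ vanishes to order at least two at $x$. Then two general points of
${\mathcal C}$ lie on a smooth conic in ${\mathcal C}$.
\end{description}}

In (iii) the vector field shows that the Lie algebra of linear automorphisms
of the cone over ${\mathcal C}$ has nonzero first prolongation. The
varieties with this property are classified in the papers cited, and all are
connected by conics. We record two consequences.

\head{Lemma 2.4.}{\it Let $S$ be in the table and let $X$ be a Fano manifold
with $b_2(X)=1$ and $\dim X=\dim S$. If $(\K_X,\psi)\cong(\K_S,\psi)$ for
general $x\in X$, then $X\cong S$.}

\head{Proof.}The tangent map of $X$ is that of $S$ followed by a linear
surjection $T_oS\to W$. The tangent lines of a conic span the second
exterior power of its linear span. Hence those of $\K_S$ span
$\Lambda^2T_oS$, and those of ${\mathcal C}$ span $\Lambda^2W$. By Theorem
2.3(i), $W=T_xX$. So the surjection is an isomorphism, and Theorem 2.3(ii)
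applies.\eop

\head{Lemma 2.5.}{\it In Theorem {\rm 2.2} suppose that $L$ is spanned and
$2\iota\ge d+3$. Then the tangent map embeds $\K_Z$ as a connected
nondegenerate submanifold of $\PP^{d-1}$ of dimension $\iota-2$.}

\head{Proof.}We have $b_2(Z)=1$. Through a general point $z$ there is a
rational curve of anticanonical degree at most $d+1$, by Mori's theorem
(cf.\ [Lu, Corollary 3.2]). It must be a line. The map $Z\to\PP^N$ given by
$|L|$ is an embedding near $z$ and takes lines isomorphically to lines. So a
line through $z$ is determined by its tangent direction. Its normal bundle
is a subsheaf of $\OO(1)^{N-1}$, and hence has no nonzero section vanishing
twice at $z$. Thus the tangent map is an embedding. Its image is connected
since $2(\iota-2)\ge d-1$, and nondegenerate by Theorem 2.3(i).\eop

\section{Proof of the main theorems}

\head{3.1. Invariants with a point insertion.}We use the argument of
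[Ko] and [Lu, Proposition 3.1] in the following form.

\head{Proposition 3.1.}{\it In the setting of {\rm \S2.1}, the genus zero
invariant with insertions $pt,\alpha_1,\dots,\alpha_m$, summed over the
classes of $h$-degree one and anticanonical degree $r$, equals
$\int_\K\kappa(\alpha_1)\cdots\kappa(\alpha_m)$.}

\head{Proof.}Represent the point class by $y$. A stable map of degree one
through $y$ has a single nonconstant component, which is free. So the moduli
space cut out by the point constraint is compact and regular. It maps
birationally onto the $m$-fold fibre product of ${\mathcal U}$ over $\K$,
compatibly with the evaluation maps. Now integrate along the fibres.\eop

Let $X$ and $S$ be as in Theorem 1.2, and identify their cohomology rings.
Together with Lemma 2.1, the proposition gives two facts.
\begin{description}
\item[(a)] The Chern classes of $\K_X$ and of $\K_S$ are given by the same
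polynomials in the classes $\kappa(\alpha)$.
\item[(b)] Every polynomial in $\psi$, the $\kappa(\alpha)$ and the Chern
classes has the same integral over $\K_X$ as over $\K_S$.
\end{description}
In particular $\K_X\ne\emptyset$, and $\chi(\OO)$, $\chi(\psi)$ and
$\chi(T_\K)$ are the same for both. Note that (a) holds on each component of
$\K_X$, whereas (b) concerns the sum over all components.

\head{3.2. Proof of Proposition 1.3.}We first show that lines restrict the
kernel of the Lefschetz operator.

\head{Lemma 3.2.}{\it In the setting of {\rm \S2.1}, let
$w\in H^{2r-2}(Y)$ satisfy $hw=0$ and $\int_{\Gamma_Y}w\ne0$. Then the
kernel of multiplication by $h$ is zero in degrees below $2r-2$, and is
spanned by $w$ in degree $2r-2$.}

\head{Proof.}Let $F$ be a resolution of the union of the covering components
of the space of lines of anticanonical degree $r$. Let $q:U\to F$ be the
universal $\PP^1$-bundle and $g:U\to Y$ the evaluation map, which has
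relative dimension $r-2$. The module $H^\ast(U)$ is free over $H^\ast(F)$
with basis $1$ and $H=g^\ast h$. Write $H^2=e_1H-e_2$.

Suppose $hx=0$, and write $g^\ast x=x_0+x_1H$. The coefficient of $H$ in
$Hg^\ast x=0$ gives $x_0=-e_1x_1$. So $g^\ast x=x_1(H-e_1)$, and likewise
$g^\ast w=w_1(H-e_1)$. Therefore $w_1g^\ast x=x_1g^\ast w$. Pushing forward
by $g$ we get
$$\Bigl(\int_{\Gamma_Y}w\Bigr)x=(g_\ast q^\ast x_1)\,w.$$
The class $g_\ast q^\ast x_1$ has degree $\deg x-(2r-2)$, and the lemma
follows.\eop

Next we recall how singular members of a pencil are counted. Let $D$ be
ample and spanned on $Y$. Let $Y=Y_0\supset Y_1\supset\cdots$ be successive
general sections by members of $|D|$. Denote by $p_s$ the dimension of the
primitive middle cohomology of $Y_s$, and by $v_s$ that of its vanishing
cohomology in $Y_{s-1}$.

The singular locus of a member of a general pencil on $Y_s$ misses the base
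locus, which is ample on that member. Hence it is finite. For $s\le d-2$ the
sum of all Milnor numbers in the pencil is
$$D^s\gamma_{d-s}(D)
=(-1)^{d-s}\bigl(\chi(Y_s)-2\chi(Y_{s+1})+\chi(Y_{s+2})\bigr)
=p_s+2v_{s+1}+v_{s+2}.\leqno(3.1)$$
The last equality is Landman's formula, which follows from the Lefschetz
theorems. In particular $\gamma_d(D)\ge0$, with equality exactly when a
general pencil has no singular member.

\vspace{2mm}\noindent{\it Step 1: there are $\tau\ge(d+3)/2$ and
$w\in H^{2\tau-2}(Y)$ such that}
$$Lw=0,\qquad\int_{\Gamma_Y}w\ne0,\leqno(3.2)$$
{\it where $\Gamma_Y$ is the cone class of the lines of anticanonical degree
$\tau$.}

Take a general pencil in $|L|$, with base locus $B$ and general member
$\Sigma$. Its total space $P={\rm Bl}_BY\subset Y\times\PP^1$ is smooth over
$\PP^1$. With the restriction $\Omega$ of a product K\"ahler form, it is a
Hamiltonian fibration whose fibre $\Sigma$ has symplectic class $L$. It
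contains the divisor $E=B\times\PP^1$. Let $e$ be the class of the section
$\{b\}\times\PP^1$, so that $E\cdot e=-1$. Reversing the orientation of the
base gives the inverse fibration $\bar P$, with section class $\bar e$ and
$E\cdot\bar e=1$.

The Seidel element ${\mathbb S}$ of $(P,e)$ is a Laurent series in $T$ with
coefficients in $H^\ast(\Sigma)$. It counts the stable holomorphic sections
in the classes $e+\beta$, $\beta\in H_2(\Sigma,\Z)$, with weight
$T^{L\cdot\beta}$. Define $\bar{\mathbb S}$ in the same way from
$(\bar P,\bar e)$. By Seidel's theorem [Se], in the generality of McDuff
[Mc],
$${\mathbb S}\ast\bar{\mathbb S}=1\quad\hbox{in }QH^\ast(\Sigma).
\leqno(3.3)$$

A holomorphic section of $P$ in the class $e+\beta$ has degree
$L\cdot\beta$ in $Y$. This degree is nonnegative. It is zero only for the
sections $\{b\}\times\PP^1$, which are regular and sweep out $B$ in the
fibre. Hence ${\mathbb S}=L+O(T)$.

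On $\bar P$ keep the complex structure of the fibres and reverse it on their
$\Omega$-orthogonal complement. The resulting almost complex structure is
compatible with $\Omega$ minus a large multiple of the area form of the
base. It makes $E$ the complex hypersurface $B\times\overline{\PP^1}$. Every
component of a stable section meets $E$ nonnegatively:
\begin{itemize}
\item a curve in a fibre does, since $L$ is ample;
\item a section not contained in $E$ does, by positivity of intersections;
\item a section in $E$ is the graph of a holomorphic map to $B$, of class
$\beta'$ say, and has intersection number $1+L\cdot\beta'$.
\end{itemize}
Since $E\cdot(\bar e+\beta)=1+L\cdot\beta$, it follows that
$\bar{\mathbb S}=T^{-1}z+O(1)$ for some $z\in H^\ast(\Sigma)$.

The coefficient of $T^{-1}$ in (3.3) gives $Lz=0$. So $z$ has no component
in $H^0(\Sigma)$. In the coefficient of $T^0$, the classical products
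therefore have no component in $H^0(\Sigma)$ either. What remains says that
the degree one invariant of $\Sigma$ with insertions $pt,L,z$ equals $1$.

By Proposition 3.1 there is thus a homogeneous component $z'$ of $z$ whose
integral over the cone class $\Gamma_\Sigma$ of the same dimension is not
zero. Write $\deg z'=2\tau-4$. The corresponding lines have anticanonical
degree $\tau-1$ in $\Sigma$ and $\tau$ in $Y$. As $Lz'=0$, the hard
Lefschetz theorem gives $2\tau-4\ge d-1$. By Lemma 2.1(ii), the Gysin image
$w\in H^{2\tau-2}(Y)$ of $z'$ satisfies (3.2).

\vspace{2mm}\noindent{\it Step 2: $A=K_Y+\tau L$ is nef.}

We follow [BSW]. Otherwise $A$ is negative on an extremal ray, whose length
then exceeds $\tau$. By [Wi2, Theorem 1.1] the contraction of this ray has a
fibre with a component $F$ of dimension at least $\tau$. By specialization,
the lines of anticanonical degree $\tau$ through a point of $F$ sweep out a
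variety of dimension at least $\tau-1$. The class $A$ is numerically trivial
on this variety, because it is trivial on the lines and on the contracted
section. Since $2\tau-1>d$, this variety and $F$ have a curve in common,
which is absurd.

\vspace{2mm}\noindent{\it Step 3: proof of {\rm (1.2)}.}

Put $j=2\tau-d-2$, so that $\deg w=d+j$, $1\le j\le d$ and $j\equiv d$
modulo $2$. If $j=d$, the lines through a point cover $Y$. Then $A$ is
numerically trivial, $(Y,L)=(\PP^d,\OO(1))$, and (1.2) is clear. So assume
$j\le d-2$.

By the base point free theorem, $D=L+tA$ is ample and spanned for all large
integers $t$. Its lines are exactly the $L$-lines of anticanonical degree
$\tau$. Multiplication by $L$ maps $H^{d+j}(Y)$ onto $H^{d+j+2}(Y)$. Hence
$w$ extends to a family $w_t$, rational in $t$, with $Dw_t=0$. For all but
finitely many $t$ we have $\int_{\Gamma_Y}w_t\ne0$. Fix such a large $t$, or
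take $t=0$.

By hard Lefschetz, $w_t=D^ju$ for some $u\in H^{d-j}(Y)$. For
$0\le s\le j$ put $u_s=D^{j-s}u|_{Y_s}$. The class $Du_s$ lies above the
middle degree of $Y_s$, where the Gysin map to $Y$ is injective. Its image
is $Dw_t=0$, so $Du_s=0$. Moreover Lemma 2.1(ii), which applies because
$\tau-j\ge2$, gives
$$\int_{\Gamma_{Y_s}}u_s=\int_{\Gamma_Y}w_t\ne0.$$
Apply Lemma 3.2 to $Y_s$ and $u_s$. Since $\deg u_s=(d-s)+(j-s)$, we get
$p_s=0$ for $s<j$. We also find that the primitive middle cohomology of
$Y_j$ is spanned by $u|_{Y_j}$. Vanishing classes are primitive, and no
nonzero vanishing class is restricted from the ambient manifold. Therefore
$$p_0=\dots=p_{j-1}=0,\qquad p_j=1,\qquad v_1=\dots=v_j=0.$$
By (3.1), $D^j\gamma_{d-j}(D)>0$, and $D^s\gamma_{d-s}(D)=0$ for $s\le j-2$.

The last equality also holds for $s=j-1$. If not, a general pencil on
$Y_{j-1}$ has a critical point, whose Milnor fibre has even complex
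dimension $d-j$. The middle homology of this Milnor fibre maps to the
vanishing homology of $Y_j$, which is zero. So its intersection form
vanishes, and the local monodromy acts on it as the identity. The Lefschetz
number of the monodromy is then $1$ plus the Milnor number. But at a
critical point this Lefschetz number is zero, by A'Campo's theorem [AC].

Taking $t=0$ gives the inequality in (1.2). For $s<j$, the identity
$$0=D^s\gamma_{d-s}(D)=(L+tA)^s\sum_{i\ge0}\binom{s+i+1}{i}
t^iA^i\gamma_{d-s-i}(L)$$
holds for infinitely many $t$, hence for all $t$. Comparing coefficients and
using induction on $s$, we obtain the equalities in (1.2).\eop

\head{3.3. Proof of Theorem 1.2 for Grassmannians.}Let $S=\Gr(k,k+l)$ with
$2\le k\le l$. Put $\K=\K_X$, $d=k+l-2$ and $\delta=l-k$. By \S2.2 and (a)
there are integral classes $a,b$ on $\K$ with
$$\psi=a+b,\qquad -K_\K=ka+lb,\qquad\hbox{so that}\quad K_\K+l\psi=\delta a.
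\leqno(3.4)$$
On $\K_S$ they are the hyperplane classes of $\PP^{k-1}$ and $\PP^{l-1}$. By
Lemma 2.4 it suffices to show that $(\K,\psi)$ is the Segre variety.

Suppose $\delta=0$. Then every component is Fano, and $\chi(\OO_\K)=1$ shows
that $\K$ is connected. By (b), $a^k\psi^{d-k}=0$ and $a\psi^{d-1}\ne0$. So
$b_2(\K)>1$, and Theorem 2.2(ii) applies. From now on let $\delta>0$.

\vspace{2mm}\noindent{\it Step 1: $a$ is nef, and each component is covered
by $a$-trivial lines.}

On $\K_S$ one has
$$c(J^1\psi)=(1+a)^l\,\frac{(1+b)^k}{1+a+b},$$
and the fraction is the total Chern class of a bundle of rank $k-1$. So
there $a^i\gamma_{d-i}(\psi)$ is divisible by $a^{l-1}=0$. By (b),
$$\sum_Y\int_Ya^i\gamma_{d-i}(\psi)=0\qquad(0\le i\le d),\leqno(3.5)$$
where $Y$ runs over the components of $\K$. For $i=0$ every summand is
nonnegative by (3.1), hence zero. So Proposition 1.3 applies to each
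$(Y,\psi)$. Denote its data by $\tau_Y$, $j_Y$ and $A_Y$.

Let $-\mu_Y\in\Z$ be the degree of $a$ on the covering lines. By (3.4),
$$\tau_Y=l+\delta\mu_Y,\qquad a=\delta^{-1}A_Y-\mu_Y\psi.$$
Since $\tau_Y\ge(d+3)/2>k$, we have $\mu_Y\ge0$. If $\mu_Y=0$, then by (1.2)
the component $Y$ contributes zero to (3.5) for every $i$. If $\mu_Y>0$, it
contributes zero for $i<j_Y$, and a positive multiple of $(-1)^i$ for
$i=j_Y$. If components with $\mu_Y>0$ existed, then (3.5) would fail for $i$
equal to the least of their numbers $j_Y$. Hence $\mu_Y=0$, $\tau_Y=l$ and
$A_Y=\delta a$ for all $Y$.

\vspace{2mm}\noindent{\it Step 2: one component is fibred over $\PP^{k-1}$.}

By the base point free theorem, each $Y$ has a morphism $\phi:Y\to V$ with
connected fibres onto a normal variety, such that $a=\phi^\ast a_0$ for an
ample line bundle $a_0$. The general fibre $F$ satisfies $-K_F=l\psi$. So
$\dim F\ge l-1$ and $\dim V\le k-1$.

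The case $\dim V=k-2$ does not occur. Indeed $F$ would be a quadric of
dimension $l$ with trivial normal bundle, and
$c(J^1\psi)|_F=(1+\psi)^{k-2}/(1-\psi)$. This gives
$a^{k-2}\gamma_l(\psi)>0$ on $Y$, contrary to (1.2).

By (b) we have on $\K$
$$a^{k-1}\psi^{l-1}=1,\qquad a^{k-2}\psi^l=l.\leqno(3.6)$$
Hence exactly one component $Y$ has $\dim V=k-1$, and (3.6) holds on that
component alone. For it $a_0^{k-1}=1$ and $(F,\psi)=(\PP^{l-1},\OO(1))$.

Let $C\subset V$ be a general complete intersection curve of members of a
very ample multiple of $a_0$. Then $\phi^{-1}(C)$ is smooth and is flat over
$C$. By [Fuj, Lemma 2.12] it is the projective bundle of an ample bundle
${\mathcal E}$ of rank $l$, with tautological class $\psi$. Adjunction and
(3.4) give $\delta\,a_0\cdot C=K_V\cdot C+\deg{\mathcal E}$. By (3.6),
$\deg{\mathcal E}=l\,a_0\cdot C$. Therefore
$$K_V\cdot a_0^{k-2}=-k.$$
Let $V'\to V$ be a resolution. It follows that $K_{V'}+ia_0$ has no sections
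for $1\le i\le k-1$. By Kawamata--Viehweg vanishing, $h^0(K_{V'}+ia_0)$ is a
polynomial in $i\ge1$ with leading term $i^{k-1}/(k-1)!$. So it equals
$\binom{i-1}{k-1}$. For $i=k$ this shows that $K_V+ka_0$ is effective of
degree zero, hence trivial. For $i=k+1$ it then gives $h^0(a_0)\ge k$. As
$a_0^{k-1}=1$, we conclude from [KoOc, Theorem 1.1] that
$(V,a_0)=(\PP^{k-1},\OO(1))$.

\vspace{2mm}\noindent{\it Step 3: conclusion.}

We may now take for $C$ a general line. The ample bundle ${\mathcal E}$ has
rank and degree $l$, so it is $\OO(1)^l$. Thus $Y$ is also covered by lines
of $a$-degree one, which have anticanonical degree $k$. We have found two
numerically independent unsplit covering families, of anticanonical degrees
$k$ and $l$, with $(k-1)+(l-1)=\dim Y$. By Occhetta's theorem [Oc] this
implies $Y=\PP^{k-1}\times\PP^{l-1}$, and $\psi=\OO(1,1)$. Finally
$\int_Y\psi^d=\int_\K\psi^d$ by (b), so $\K=Y$.\eop

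\head{3.4. Proof of Theorem 1.2 for spinor varieties.}We need a bound for
linear symmetries. For $M\subset\PP(W)$ let
${\mathfrak a}(M)\subset{\mathfrak{gl}}(W)$ be the Lie algebra of the group
preserving the cone over $M$.

\head{Lemma 3.3.}{\it If $M\subset\PP(W)=\PP^{2m-1}$ is a connected
nondegenerate submanifold of dimension $m\ge3$, then
$\dim{\mathfrak a}(M)\le(m+1)^2$.}

\head{Proof.}Take general vectors $u_0,\dots,u_m$ in the cone over $M$, and
let $T_0,\dots,T_m\subset W$ be the tangent spaces of the cone at these
vectors. Each has dimension $m+1$. No nonzero vector lies in all tangent
spaces, because $M$ is not a cone.

We claim that $\bigcap T_i=0$. Subspaces which pairwise meet in codimension
one either share a subspace of codimension one, or lie in a space of one
dimension more. Both are impossible here, so $\dim(T_0\cap T_1)\le m-1$.
Each further $T_i$ lowers the dimension of the intersection as long as it is
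positive. This proves the claim.

The span $U$ of the $u_i$ is a general subspace of dimension $m+1$, since a
general $\PP^m$ meets $M$ in a curve that spans it. By Bertini's theorem
$U+T_i=W$. Suppose that $\xi\in{\mathfrak a}(M)$ kills all $u_i$. Then $\xi$
preserves each $T_i$, and $\xi(W)=\xi(T_i)\subset T_i$. Hence $\xi=0$. So
$\xi\mapsto(\xi u_i)$ embeds ${\mathfrak a}(M)$ in $\bigoplus T_i$.\eop

Let $S=S_n$, $m=n-2\ge3$ and $Z=\K_X$. Since $b_4(S)=1$, (a) gives
$-K_Z=(m+2)\psi$. By (b), $\chi(\OO_Z)=1$. So $Z$ is a connected Fano
manifold of dimension $2m$, and $b_2(Z)=1$. Kodaira--Nakano vanishing gives
$H^i(\psi)=0$ for $i\ge1$ and $H^i(T_Z)=0$ for $i\ge2$. Comparing with
$\Gr(2,m+2)$ by (b), we get
$$h^0(Z,\psi)=\binom{m+2}{2},\qquad h^0(Z,T_Z)\ge(m+2)^2-1.\leqno(3.7)$$
By Lemma 2.5, the lines of $Z$ through a general point $z$ form a connected
nondegenerate submanifold $M\subset\PP^{2m-1}$ of dimension $m$. Let $\psi'$
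be its hyperplane class.

We claim that the secant variety of $M$ is all of $\PP^{2m-1}$. Suppose not.
Then $M$ projects isomorphically into $\PP^{2m-2}$. This forces $m\ge4$,
since hypersurfaces are linearly normal. By the Barth--Larsen theorem [La],
$H^2(M,\Z)=\Z\psi'$. Applying Lemma 2.1 twice expresses $c_1(M)$ as the
image under $\kappa\kappa$ of a class in $H^6(X)$, and this class is the
same as for $S$. By \S2.2 we therefore have $-K_M=2a+mb$ and $\psi'=a+b$,
with integral classes $a$ and $b$. Thus
$$-K_M=\bigl(2+(m-2)\beta\bigr)\psi'\quad\hbox{for some }\beta\in\Z.
\leqno(3.8)$$

The linear part of a vector field vanishing at $z$ lies in
${\mathfrak a}(M)$. By (3.7) and Lemma 3.3,
$$h^0(T_Z)>2m+(m+1)^2\ge\dim Z+\dim{\mathfrak a}(M).$$
So a nonzero vector field vanishes to order at least two at $z$. By Theorem
2.3(iii), $M$ is connected by conics. A rational curve through two general
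points has anticanonical degree at least $m+1$, so $\beta\ge1$ in (3.8). By
Theorem 2.2(i), $M$ is then a quadric or a linear space. Neither spans
$\PP^{2m-1}$, and the claim is proved.

Let $F^i\subset{\rm Sym}^iT_z^\ast Z$ be the space of leading terms of the
sections of $\psi$ that vanish to order $i$ at $z$. The quadrics in $F^2$
vanish on $M$, since a section vanishing twice on a line vanishes on all of
it. As $z$ is general, the partial derivatives of elements of $F^{i+1}$ lie
in $F^i$ [GrHa, \S1]. So a cubic in $F^3$ is singular along $M$, and
therefore vanishes on the secant variety. Hence $F^i=0$ for $i\ge3$, and
(3.7) gives
$$\dim F^2=\binom{m+2}{2}-1-2m=\binom m2.$$
By Castelnuovo's theorem, an irreducible nondegenerate variety of
codimension $c$ lies on at most $\binom{c+1}{2}$ independent quadrics, and
equality forces minimal degree (see [Za]). Here $c=m-1$, so $M$ has degree
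$m$. By the classification of varieties of minimal degree [EiHa], $M$ is the
Segre variety $\PP^1\times\PP^{m-1}$. Lemma 2.4 now gives $Z=\Gr(2,n)$, and
a second application gives $X=S_n$.\eop

\head{3.5. The remaining cases of Theorem 1.2.}Projective spaces and
quadrics are covered by Theorem 2.2(i). In the three cases left
$b_4(S)=1$. So by (a), $-K_\K$ is the same positive multiple of $\psi$ on
$\K=\K_X$ as on $\K_S$. By (b), $\chi(\OO_\K)=1$, so $\K$ is a connected
Fano manifold. By Lemma 2.4 it remains to identify $(\K,\psi)$.

For $S=LG_n$ we have $\dim\K=n-1$ and $-K_\K=n\,\kappa(h^2/2)$. The class
$\kappa(h^2/2)=\psi/2$ is integral. Hence $(\K,\psi)=(\PP^{n-1},\OO(2))$.

For $S=E_6/P_1$ we have $\dim\K=10$, $-K_\K=8\psi$ and
$h^0(\psi)=\chi(\psi)=16$. Hence $\K=S_5$ by Theorem 2.2(iii).

For $S=E_7/P_7$ we have $\dim\K=16$ and $-K_\K=12\psi$. Since also
$b_6(S)=1$, formula (2.1) shows that $\ch_2T_\K$ is the same multiple of
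$\psi^2$ as on $E_6/P_1$. By Lemmas 2.5 and 2.1, the lines of $\K$ through a
general point form a connected nondegenerate tenfold $M\subset\PP^{15}$ with
$-K_M=\OO(8)$. So $M=S_5$ by Theorem 2.2(iii), and $\K=E_6/P_1$ by Lemma
2.4.\eop

\head{3.6. Proofs of Theorem 1.1 and Corollary 1.4.}Identify $X$ with $S$ by
a diffeomorphism under which $\omega$ is joined to $\omega_S$ by a path of
symplectic forms. The Chern classes and the Gromov--Witten invariants are
constant along the path. Since $b_2=1$, the class $[\omega]$ is a positive
multiple of $[\omega_S]$, and hence of $c_1(X)$. So $X$ is Fano, and Theorem
1.2 applies. This proves Theorem 1.1.

Let $J_0$ be the standard complex structure on $S$, and let $J$ be any
integrable one compatible with $\omega_S$. Theorem 1.1 gives a
biholomorphism $g:(S,J)\to(S,J_0)$. The forms
$\omega_t=(1-t)\omega_S+t\,g_\ast\omega_S$ are cohomologous K\"ahler forms
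for $J_0$. Moser's argument gives an isotopy $\rho_t$ with
$\rho_t^\ast\omega_t=\omega_S$. Then $\rho_t^\ast J_0$ is a path of
compatible integrable structures starting at $J_0$. The symplectomorphism
$\rho_1^{-1}\circ g$ carries $J$ to its endpoint.\eop

\section{Examples}

\head{Example 4.1.}Irreducibility is needed in Theorem 1.1. The Hirzebruch
surface ${\mathbb F}_2$ is a specialization of $\PP^1\times\PP^1$ in a
smooth projective family. So the two surfaces are symplectically deformation
equivalent, but they are not biholomorphic.

\head{Example 4.2.}Theorem 1.1 does not extend to all rational homogeneous
spaces with $b_2=1$. Pasquier and Perrin [PaPe] constructed a smooth
projective family whose general member is the Grassmannian of isotropic
planes in a $7$-dimensional orthogonal space, and whose special member is a
non-homogeneous $G_2$-variety. These two manifolds are symplectomorphic. In
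particular their spaces of lines through a general point satisfy (a) and (b)
of \S3.1.

\begin{thebibliography}{FuHw2}

\bibitem[AC]{AC} N. A'Campo, {\it Le nombre de Lefschetz d'une monodromie},
Indag. Math., {\bf 35}(1973), 113--118.
\bibitem[ArCa]{ArCa} C. Araujo and A.-M. Castravet, {\it Polarized minimal
families of rational curves and higher Fano manifolds}, Amer. J. Math.,
{\bf 134}(2012), 87--107.
\bibitem[BSW]{BSW} M. Beltrametti, A. Sommese and J. Wi\'sniewski,
{\it Results on varieties with many lines and their applications to
adjunction theory}, Lect. Notes Math. {\bf 1507}, Springer, 1992,
pp. 16--38.
\bibitem[BiJe]{BiJe} P. Biran and Y. Jerby, {\it The symplectic topology of
projective manifolds with small dual}, Int. Math. Res. Not., (2013),
4413--4450.
\bibitem[Br]{Br} E. Brieskorn, {\it Ein Satz \"uber die komplexen
Quadriken}, Math. Ann., {\bf 155}(1964), 184--193.
\bibitem[Ein]{Ein} L. Ein, {\it Varieties with small dual varieties, I},
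Invent. Math., {\bf 86}(1986), 63--74.
\bibitem[EiHa]{EiHa} D. Eisenbud and J. Harris, {\it On varieties of minimal
degree (a centennial account)}, Proc. Sympos. Pure Math. {\bf 46}, Part 1,
1987, pp. 3--13.
\bibitem[FuHw1]{FuHw1} B. Fu and J.-M. Hwang, {\it Classification of
non-degenerate projective varieties with non-zero prolongation and
application to target rigidity}, Invent. Math., {\bf 189}(2012), 457--513.
\bibitem[FuHw2]{FuHw2} B. Fu and J.-M. Hwang, {\it Special birational
transformations of type $(2,1)$}, J. Algebraic Geom., {\bf 27}(2018),
55--89.
\bibitem[Fuj]{Fuj} T. Fujita, {\it On polarized manifolds whose adjoint
bundles are not semipositive}, Adv. Stud. Pure Math. {\bf 10}, 1987,
pp. 167--178.
\bibitem[GrHa]{GrHa} P. Griffiths and J. Harris, {\it Algebraic geometry and
local differential geometry}, Ann. Sci. \'Ecole Norm. Sup., {\bf 12}(1979),
355--452.
\bibitem[HiKo]{HiKo} F. Hirzebruch and K. Kodaira, {\it On the complex
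projective spaces}, J. Math. Pures Appl., {\bf 36}(1957), 201--216.
\bibitem[HM1]{HM1} J.-M. Hwang and N. Mok, {\it Rigidity of irreducible
Hermitian symmetric spaces of the compact type under K\"ahler deformation},
Invent. Math., {\bf 131}(1998), 393--418.
\bibitem[HM2]{HM2} J.-M. Hwang and N. Mok, {\it Varieties of minimal
rational tangents on uniruled projective manifolds}, Several Complex
Variables, MSRI Publ. {\bf 37}, 1999, pp. 351--389.
\bibitem[HM3]{HM3} J.-M. Hwang and N. Mok, {\it Prolongations of
infinitesimal linear automorphisms of projective varieties and rigidity of
rational homogeneous spaces of Picard number 1 under K\"ahler deformation},
Invent. Math., {\bf 160}(2005), 591--645.
\bibitem[Ke]{Ke} S. Kebekus, {\it Families of singular rational curves},
J. Algebraic Geom., {\bf 11}(2002), 245--256.
\bibitem[KoOc]{KoOc} S. Kobayashi and T. Ochiai, {\it Characterizations of
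complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ.,
{\bf 13}(1973), 31--47.
\bibitem[Ko]{Ko} J. Koll\'ar, {\it Low degree polynomial equations:
arithmetic, geometry and topology}, Progr. Math. {\bf 168}, Birkh\"auser,
1998, pp. 255--288.
\bibitem[LPS]{LPS} A. Lanteri, M. Palleschi and A. Sommese, {\it On the
discriminant locus of an ample and spanned line bundle}, J. Reine Angew.
Math., {\bf 477}(1996), 199--219.
\bibitem[La]{La} M. E. Larsen, {\it On the topology of complex projective
manifolds}, Invent. Math., {\bf 19}(1973), 251--260.
\bibitem[Lu]{Lu} G. Lu, {\it Symplectic capacities of toric manifolds and
related results}, Nagoya Math. J., {\bf 181}(2006), 149--184.
\bibitem[Mc]{Mc} D. McDuff, {\it Quantum homology of fibrations over $S^2$},
Internat. J. Math., {\bf 11}(2000), 665--721.
\bibitem[Mok]{Mok} N. Mok, {\it Recognizing certain rational homogeneous
manifolds of Picard number 1 from their varieties of minimal rational
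tangents}, AMS/IP Stud. Adv. Math. {\bf 42}, 2008, pp. 41--61.
\bibitem[Muk]{Muk} S. Mukai, {\it Biregular classification of Fano 3-folds
and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. U.S.A.,
{\bf 86}(1989), 3000--3002.
\bibitem[Oc]{Oc} G. Occhetta, {\it A characterization of products of
projective spaces}, Canad. Math. Bull., {\bf 49}(2006), 270--280.
\bibitem[PaPe]{PaPe} B. Pasquier and N. Perrin, {\it Local rigidity of
quasi-regular varieties}, Math. Z., {\bf 265}(2010), 589--600.
\bibitem[Ru]{Ru} Y. Ruan, {\it Virtual neighborhoods and pseudo-holomorphic
curves}, Turkish J. Math., {\bf 23}(1999), 161--231.
\bibitem[Se]{Se} P. Seidel, {\it $\pi_1$ of symplectic automorphism groups
and invertibles in quantum homology rings}, Geom. Funct. Anal.,
{\bf 7}(1997), 1046--1095.
\bibitem[St]{St} J. Starr, {\it Symplectic invariance of rational surfaces
on K\"ahler manifolds}, arXiv:1803.06412.
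\bibitem[Wi1]{Wi1} J. Wi\'sniewski, {\it On a conjecture of Mukai},
Manuscripta Math., {\bf 68}(1990), 135--141.
\bibitem[Wi2]{Wi2} J. Wi\'sniewski, {\it On contractions of extremal rays of
Fano manifolds}, J. Reine Angew. Math., {\bf 417}(1991), 141--157.
\bibitem[Yau]{Yau} S.-T. Yau, {\it Calabi's conjecture and some new results
in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A., {\bf 74}(1977),
1798--1799.
\bibitem[Za]{Za} F. L. Zak, {\it Projective invariants of quadratic
embeddings}, Math. Ann., {\bf 313}(1999), 507--545.

\end{thebibliography}
\end{document}
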